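\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{Def}{Definition}
\newtheorem*{Ex}{Example}
\newtheorem*{Rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\HT}{\mathrm{H10}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}

\title{Hilbert's tenth problem for power series in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Hilbert's tenth problem is undecidable over every field between $k(x,y)$ and $k((x,y))$, where $k$ is an arbitrary field of characteristic zero. In particular, it is undecidable over all function fields of transcendence degree at least two in characteristic zero, over fields of meromorphic functions in several complex variables, and over the ring of entire functions on $\C^n$ for $n\geq 2$. We also show that the order valuation of a two-dimensional regular henselian local ring is existentially definable in its fraction field whenever the residue field is finite or PAC. This gives undecidability for $\F_q((x,y))$ and for the fraction field of $\Z_p[[T]]$.
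\end{abstract}

\maketitle

\section{Introduction}

The model theory of a henselian valued field is governed by its valuation. In residue characteristic $0$, the theorem of Ax, Kochen and Ershov shows, for example, that $\C((x))$ and $\C((x))((y))$ are decidable, even with constants for $x$ and $y$. Moreover, the valuation can usually be recovered from the field operations. The model for this is Julia Robinson's formula
$$\C[[x]]=\{a\in\C((x))\mid \exists b\;\; 1+xa^2=b^2\},$$
and Jahnke and Koenigsmann (\cite{JK15}) have given general conditions on the residue field and on the absolute Galois group under which a henselian valuation is definable without parameters.

Much less is known when the valuation ring is replaced by a henselian local ring of higher dimension. The basic example is $k[[x,y]]$, whose fraction field $k((x,y))$ lies between two familiar fields:
$$k(x,y)\;\subseteq\; k((x,y))\;\subseteq\; k((x))((y)).$$
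The field in the middle is hilbertian, so it has no non-trivial henselian valuation (\cite{FJ08}, Chapter 15). Delon (\cite{Del81}) showed that the first-order theory of $k[[x,y]]$ is undecidable. On the other hand, by effective Artin approximation (\cite{BDLD79}), one can decide whether a system of polynomial equations over $\Z[x,y]$ has a solution in $\C[[x,y]]$, or in $\F_q[[x,y]]$. Between these two results lies the question whether one can decide solvability in the \emph{field} $k((x,y))$. This is Hilbert's tenth problem for $k((x,y))$. To our knowledge, it has not been answered for $k=\C$ or for $k=\F_q$.

Two neighbouring cases have been studied in some depth. For function fields of characteristic $0$, undecidability is known in the formally real case (\cite{Den78}, \cite{MB05}), over subfields of $p$-adic fields (\cite{KR95}, \cite{MB05}, \cite{Eis07}), and in transcendence degree at least two over algebraically closed fields (\cite{KR92}, \cite{Eis04}). It is also known over certain valued fields under a finiteness condition on cohomological dimension (\cite{DD12}), and over many large fields (\cite{BDD23}). Each of these results needs a hypothesis on the constants. For analytic and meromorphic functions of several complex variables, Pheidas and Vidaux (\cite{PV17}) proved undecidability in a language with additional predicates, including one for evaluation at a point.

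We prove two results. The first says that Hilbert's tenth problem is undecidable over \emph{every} field $K$ with
$$k(x,y)\subseteq K\subseteq k((x,y,x_3,\dots,x_n)),$$
where $k$ is \emph{any} field of characteristic $0$ (Theorem \ref{main}). This covers $\C((x,y))$ and its subfield of meromorphic germs. It removes all hypotheses on the constants for function fields of transcendence degree at least two in characteristic $0$ (Corollary \ref{function}). It also settles the problem for meromorphic and for entire functions on $\C^n$, $n\geq2$, with no extra predicates (Corollaries \ref{mero} and \ref{entire}). The second result concerns a regular henselian local ring of dimension two with finite or PAC residue field. It says that the order valuation, although it is not henselian, is existentially definable in the fraction field (Theorem \ref{def}). We deduce undecidability for $\F_q((x,y))$ and for the fraction field of $\Z_p[[T]]$.

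Section 2 contains the tools for the first result. As in the work of Denef (\cite{Den78}), integers are represented by points on a twisted elliptic curve. Following Kim and Roush (\cite{KR92}), we use two such curves, and a quadratic form to compare them. Pfister forms with additional constant slots were used to detect algebraic dependence by Pop (\cite{Pop02}), and for Hilbert's tenth problem by Degroote and Demeyer (\cite{DD12}). Two obstacles have to be overcome. Over a power series field our elliptic curves have uncountably many points. We show that, after two blow-ups, the linear term of each point is nevertheless an integer. (An integrality statement of a similar kind, proved analytically, is central to \cite{PV17}.) Furthermore, $k$ may have infinite cohomological dimension. We show that a suitable Pfister form can always be found over a number field.

Section 3 contains the proofs of both results. They are independent, and they use valuations differently. The first proof defines no valuation: it uses a condition which is sufficient over $k(x,y)$ and necessary over $k((x,y))$, and this is why it applies to all intermediate fields. The second proof is a version of Robinson's formula in which squares are replaced by norms, and it relies on Hensel's Lemma. Neither method applies in dimension one, for instance to $\C(t)$ or $\F_p((t))$. We also leave open the case of $k((x,y))$ when $k$ has positive characteristic and is neither finite nor PAC.

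\section{Elliptic curves and Pfister forms}

\subsection{Diophantine problems}\label{dioph}
We write $k((x_1,\dots,x_n))$ for the fraction field of $k[[x_1,\dots,x_n]]$. For a valued field $(K,w)$, the valuation ring, its maximal ideal and the residue field are denoted by $\cO_w$, $\m_w$ and $Kw$.

\begin{Def}
Let $A$ be a ring and $c$ a finite tuple from $A$. Then $\HT(A;c)$ is the problem of deciding whether a finite system of polynomial equations with coefficients in $\Z[c]$ has a solution in $A$.
\end{Def}

For a field, this is equivalent to deciding existential sentences in the language of rings with constants for $c$. By the theorem of Davis, Putnam, Robinson and Matiyasevich (\cite{Mat70}), $\HT(\Z)$ is undecidable.

Let $\Lambda$ be a finite-dimensional algebra over a subfield $F$ of $K$. After choosing a basis, equations over $K\otimes_F\Lambda$ become equations over $K$ whose coefficients involve the structure constants of $\Lambda$. In particular, existential statements about a finite extension of $K$ translate effectively into existential statements about $K$, using finitely many further parameters. For $K(\zeta)$, where $\zeta$ is a root of unity, no parameters are needed. Indeed, all irreducible factors of the cyclotomic polynomial over $K$ have the same degree and define the same extension, so we may quantify over a monic factor of that degree.

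\subsection{Elliptic curves over power series fields}\label{ell}
Throughout the paper, $E$ is the elliptic curve $Y^2=X^3+X+1$ over $\Q$, with origin $O$. Its $j$-invariant $6912/31$ is not integral, so $E$ has endomorphism ring $\Z$ over every field of characteristic $0$. The functions $u=1/X$ and $z=Y/X^2$ generate $\Q(E)$ and satisfy
$$z^2=f(u),\qquad\text{where } f(u)=u+u^3+u^4.$$
The function $z$ is odd and is a local parameter at $O$.

Let $k$ be a field of characteristic $0$ and let $\Q(x,y)\subseteq K\subseteq k((x,y))$. Put
$$s=y/x,\qquad t=x^2/y,\qquad\text{so that}\qquad x=st,\quad y=s^2t.$$
These are coordinates at the point where the exceptional curves of two successive blow-ups meet. Since $x^iy^j=s^{i+2j}t^{i+j}$, we have
\begin{equation}\label{both}
k[[x,y]]\subseteq k[s][[t]]\cap k[t][[s]]\subseteq k[[s,t]].
\end{equation}
Let $L=K(z_1,z_2)$, where $z_1^2=f(s)$ and $z_2^2=f(t)$. Inverting the power series $f$ gives $s\in\Q[[z_1^2]]$ and $t\in\Q[[z_2^2]]$. Hence $L$ embeds into the fraction field of
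$$B=k[[z_1,z_2]].$$
Let $\m$ be the maximal ideal of $B$, and let $\sigma_i$ be the automorphism of $B$ which changes the sign of $z_i$. Both $\sigma_i$ fix $K$, so $[L:K]=4$. For $i=1,2$, consider the group
$$A_i(K)=\{Q\in E(K(z_i))\mid \sigma_iQ=-Q\}.$$
Let $P_1\in A_1(K)$ be the point with $(u,z)=(s,z_1)$, and let $P_2\in A_2(K)$ be the point with $(u,z)=(t,z_2)$.

The groups $A_i(K)$ may be uncountable. The next proposition is all that we need to know about them.

\begin{Prop}\label{rigid}
There are homomorphisms $\nu_i\colon A_i(K)\to\Z$ with $\nu_i(P_i)=1$ such that for all $Q_1\in A_1(K)$ and $Q_2\in A_2(K)$,
$$z(2Q_1+2Q_2)\;\in\; 2\nu_1(Q_1)z_1+2\nu_2(Q_2)z_2+\m^2.$$
\end{Prop}
\begin{proof}
A rational map from a regular scheme to an abelian variety is defined everywhere (\cite{BLR90}, \S 8.4, Corollary 6). Thus $E(L)\subseteq E(B)$.

Take $Q\in A_1(K)$. Let $Q_0\in E(k)$ be its reduction modulo $\m$, and let $\overline{Q}\in E(k[[z_1]])$ be its reduction modulo $z_2$. As $\sigma_1$ acts trivially on $B/\m$, we have $2Q_0=O$.

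By (\ref{both}), $K(z_1)$ is contained in $k(s,z_1)((t))$. Hence its residue field with respect to the $z_2$-adic valuation is contained in $k(s,z_1)$, and $\overline{Q}$ is rational over this field. Now $k(s,z_1)$ is the function field of $E$ over $k$, with generic point $P_1$, and $k((z_1))$ is its completion at $O$. Therefore $\overline{Q}=\psi(P_1)$ for a morphism $\psi\colon E\to E$ over $k$ with $\psi(O)=Q_0$. This means that
$$\overline{Q}=nP_1+Q_0$$
for a unique $n\in\Z$. Put $\nu_1(Q)=n$. Then $\nu_1$ is a homomorphism and $\nu_1(P_1)=1$.

Since $2Q$ reduces to $O$, we have $z(2Q)\in\m$. Modulo $z_2$, this element equals $z(2nP_1)\in 2nz_1+z_1^2k[[z_1]]$. As $z$ is odd, $\sigma_1$ changes the sign of $z(2Q)$, so the coefficient of $z_2$ vanishes. Hence $z(2Q)\in 2nz_1+\m^2$.

The same argument applies to $A_2(K)$, using the other inclusion in (\ref{both}). Finally, by the formal group law, $z$ is additive modulo $\m^2$ on the points of $E(B)$ which reduce to $O$.
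\end{proof}

\subsection{Test forms}
All fields in this subsection have characteristic $0$. We write $H^n(F)$ for $H^n(G_F,\Z/2\Z)$, and $(a)\in H^1(F)$ for the class of $a\in F^\times$. The $n$-fold Pfister form $\pf{a_1,\dots,a_n}$ is $\langle1,-a_1\rangle\otimes\dots\otimes\langle1,-a_n\rangle$, and the $0$-fold Pfister form is $\langle 1\rangle$. We use the following consequence of the Milnor conjecture and the Arason--Pfister Hauptsatz, for $n\leq 4$ only.

\begin{Thm}[\cite{Voe03}, \cite{OVV07}]\label{milnor}
The form $\pf{a_1,\dots,a_n}$ is isotropic over $F$ if and only if $(a_1)\cup\dots\cup(a_n)=0$ in $H^n(F)$.
\end{Thm}

We also need Springer's theorem (\cite{Lam05}, Chapter VI): if $q$ is anisotropic over $F$, then $q$ and $q\otimes\pf{T}$ are anisotropic over $F((T))$. Recall further that $\cd_2F(E)\leq\cd_2F+1$, and that $\cd_2M=2$ for a totally imaginary number field $M$ (\cite{Ser97}, Chapter II, \S4). Every element of $H^2(M)$ is the class of a quaternion algebra, and hence is a symbol.

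\begin{Lem}\label{cores}
Let $M$ be a totally imaginary number field. Every element of $H^3(M(E))$ is a finite sum of classes
$$\cor_{M'(E)/M(E)}\bigl(\beta\cup(g)\bigr),$$
where $M'/M$ is finite, $\beta\in H^2(M')$ and $g\in M'(E)^\times$.
\end{Lem}
\begin{proof}
Let $V=H^1(\overline{\Q}(E))$ be the group of square classes of $\overline{\Q}(E)$. We have $\cd_2\overline{\Q}(E)\leq1$, and $\cd_2M'=2$ for all finite $M'/M$. So the Hochschild--Serre spectral sequence gives isomorphisms
$$H^3(M'(E))\cong H^2(G_{M'},V).$$
They commute with corestriction, and they send $\beta\cup(g)$ to $\beta\cup g$, where $g$ is viewed in $H^0(G_{M'},V)$.

Each pair $(M',g)$ defines a map from the permutation module $\F_2[G_M/G_{M'}]$ to $V$. By Shapiro's Lemma, the induced map on $H^2$ is $\beta\mapsto\cor(\beta\cup g)$. The direct sum of all these modules maps onto $V$. Since $\cd_2M=2$, the functor $H^2(G_M,-)$ is right exact on discrete $\F_2[G_M]$-modules, and the claim follows.
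\end{proof}

\begin{Def}
Let $\varphi$ be a Pfister form over a number field $M$, let $k$ be a field, and write $k\otimes_\Q M=\prod_jk_j$ as a product of fields. We call $\varphi$ a \emph{test form} for $k$ if
\begin{enumerate}
\item $\varphi$ is anisotropic over at least one $k_j$, and
\item $\varphi\otimes\pf{a,b}$ is isotropic over $k_j(E)$ for every $j$ and all $a,b\in\Q(E)^\times$.
\end{enumerate}
\end{Def}

\begin{Ex}
If $k$ is algebraically closed, then $\langle1\rangle$ is a test form for $k$ by Tsen's theorem.
\end{Ex}

\begin{Prop}\label{test}
Every field $k$ of characteristic $0$ has a test form.
\end{Prop}
\begin{proof}
Let $m\in\{0,1,2\}$ be maximal such that there are a number field $M\subseteq k^{\mathrm{alg}}$ containing $\sqrt{-1}$ and an $m$-fold Pfister form $\varphi$ over $M$ which is anisotropic over $kM$. Then condition (1) holds. Note that each $k_j$ is the compositum of $k$ with a conjugate of $M$.

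Fix $j$ and $a,b\in\Q(E)^\times$, and let $\xi\in H^{m+2}(M(E))$ be the symbol corresponding to $\varphi\otimes\pf{a,b}$. By Theorem \ref{milnor}, it suffices to show that $\xi$ vanishes over $k_j(E)$.

If $m=2$, then $\xi=0$, because $\cd_2M(E)\leq3$.

If $m=1$, write $\xi$ as in Lemma \ref{cores}. Each class $\beta\in H^2(M')$ which occurs is a symbol. By the maximality of $m$, it vanishes over every factor $k'$ of $k_j\otimes_MM'$. By the double coset formula, the restriction of $\cor(\beta\cup(g))$ to $k_j(E)$ is the sum of the corestrictions of $\beta\cup(g)$ from the fields $k'(E)$. So it is zero.

If $m=0$, let $k_0$ be the field of algebraic numbers in $k_j$. By the maximality of $m$, every algebraic number $\gamma$ is a square in $k_j(\gamma)$. As $k_j/k_0$ is regular, $\gamma$ is already a square in $k_0(\gamma)$. Thus no finite extension of $k_0$ has a quadratic extension, and $\cd_2k_0=0$. Hence $\cd_2k_0(E)\leq1$, and $\xi$ vanishes over $k_0(E)$.
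\end{proof}

\section{Main results}

\subsection{Residue fields of characteristic zero}
We keep the notation of \S\ref{ell}. Our first aim is to express that two vectors in $\Z^2$ are proportional.

\begin{Def}
Fix a Pfister form $\varphi$ over a number field $M$. For $Q,Q'\in E(L)$, we write $Q\sim Q'$ if
$$a=z(2Q)\qquad\text{and}\qquad b=z(2Q')$$
are defined and non-zero, and $\varphi\otimes\pf{a,b}$ has a zero over $L\otimes_\Q M$ whose coordinates generate the unit ideal.
\end{Def}

We have $L=K\otimes_{\Q(x,y)}\Q(x,y,z_1,z_2)$. So by \S\ref{dioph}, the sets $A_i(K)$, the group law and the relation $\sim$ are given by existential formulae over $K$ with parameters $x,y$. These formulae depend on $M$ and $\varphi$, but not on $K$.

\begin{Prop}\label{prop}\mbox{}
\begin{enumerate}
\item Let $\tilde k\supseteq M$ be a field over which $\varphi$ is anisotropic, and let $K=\tilde k((x,y))$. If $Q_i,Q_i'\in A_i(K)$ satisfy $Q_1+Q_2\sim Q_1'+Q_2'$, then
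$$\nu_1(Q_1)\,\nu_2(Q_2')=\nu_2(Q_2)\,\nu_1(Q_1').$$
\item Let $\varphi$ be a test form for $k$, and let $K=k(x,y)$. If $(n_1,n_2)$ and $(n_1',n_2')$ are non-zero proportional vectors in $\Z^2$, then
$$n_1P_1+n_2P_2\sim n_1'P_1+n_2'P_2.$$
\end{enumerate}
\end{Prop}
\begin{proof}
(1) Assume that the equation fails. By Proposition \ref{rigid}, the elements $a=z(2Q_1+2Q_2)$ and $b=z(2Q_1'+2Q_2')$ of $B=\tilde k[[z_1,z_2]]$ lie in $\m$ and have linearly independent linear terms. Hence $B=\tilde k[[a,b]]$. We obtain a ring homomorphism
$$L\otimes_\Q M\longrightarrow\Frac B\subseteq\tilde k((a))((b)).$$
It sends the given zero of $\varphi\otimes\pf{a,b}$ to a non-trivial zero. This contradicts Springer's theorem.

(2) The two points have the form $dP$ and $d'P$, where $d,d'\in\Z\setminus\{0\}$ and $P$ is a non-trivial integral combination of $P_1$ and $P_2$. Here $L=k(E\times E)$, and $P$ is the image of the generic point under a surjective homomorphism $E\times E\to E$. So $P$ defines a $k$-embedding $k(E)\to L$. It maps the functions $z\circ[2d]$ and $z\circ[2d']$ in $\Q(E)^\times$ to $a$ and $b$. As $\varphi$ is a test form, $\varphi\otimes\pf{a,b}$ has a non-trivial zero over each factor $k_j(E)$ of $k(E)\otimes_\Q M$. Together, these give the required zero over $L\otimes_\Q M$.
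\end{proof}

\begin{Thm}\label{main}
Let $k$ be a field of characteristic $0$ and let $n\geq2$. For every field $K$ with
$$k(x,y)\subseteq K\subseteq k((x,y,x_3,\dots,x_n)),$$
the problem $\HT(K;x,y)$ is undecidable.
\end{Thm}
\begin{proof}
By Proposition \ref{test}, there is a test form $\varphi$ for $k$, defined over a number field $M$. Choose a factor $k_j$ of $k\otimes_\Q M$ over which $\varphi$ is anisotropic, and put $\tilde k=k_j((x_3))\cdots((x_n))$. Then $\varphi$ is anisotropic over $\tilde k$, and
$$k(x,y)\subseteq K\subseteq\tilde k((x,y)).$$

Any diophantine equation over $\Z$ can be effectively rewritten as a finite system $D$ of equations of the forms $\xi_i=1$, $\xi_i+\xi_j=\xi_h$ and $\xi_i\xi_j=\xi_h$. Let $\theta_D$ be the existential sentence with constants $x,y$ which says that there are points $R_i\in A_1$ and $S_i\in A_2$, one pair for each unknown $\xi_i$, such that
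\begin{align*}
P_1+P_2&\sim(2R_i+P_1)+(2S_i+P_2)&&\text{for each unknown }\xi_i,\\
R_i&=P_1&&\text{for each equation }\xi_i=1,\\
R_i+R_j&=R_h&&\text{for each equation }\xi_i+\xi_j=\xi_h,\\
R_i+P_2&\sim(2R_h+R_i)+(2S_j+P_2)&&\text{for each equation }\xi_i\xi_j=\xi_h.
\end{align*}
We claim that $K\models\theta_D$ if and only if $D$ has a solution in $\Z$.

Let $(n_i)$ be a solution of $D$, and put $R_i=n_iP_1$ and $S_i=n_iP_2$. The first line compares the vectors $(1,1)$ and $(2n_i+1,2n_i+1)$. The last line compares $(n_i,1)$ and $(2n_h+n_i,2n_j+1)$, where $n_h=n_in_j$. In both cases the vectors are non-zero and proportional. By Proposition \ref{prop}(2), $\theta_D$ holds in $k(x,y)$, and hence in $K$.

Conversely, assume that $\theta_D$ holds in $K$. Then it holds in $\tilde k((x,y))$. Take witnesses in this field and put $n_i=\nu_1(R_i)$. By Proposition \ref{prop}(1), the first line gives $\nu_2(S_i)=n_i$. The last line then gives $n_i(2n_j+1)=2n_h+n_i$, that is, $n_in_j=n_h$. The remaining equations hold because $\nu_1$ is a homomorphism with $\nu_1(P_1)=1$. So $(n_i)$ solves $D$.

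This proves the claim. As $\theta_D$ is computable from $D$, we have reduced $\HT(\Z)$ to $\HT(K;x,y)$.
\end{proof}

\begin{Rem}
In this generality, the proof could not have gone through a definition of the order valuation. Take $k=\C(w_1,w_2,\dots)$ and $K=k(x,y)$. Any finite set of parameters is fixed by the automorphism $w_i\mapsto w_i/x$ for some $i$, and this automorphism moves the valuation ring.
\end{Rem}

For rings, the theorem shows that a single inequation changes the decidability result of \cite{BDLD79} into an undecidability result.

\begin{Cor}\label{ring}
Let $k$ be a field of characteristic $0$, and let $A$ be a ring with $k[x,y]\subseteq A\subseteq k[[x,y,x_3,\dots,x_n]]$. It is undecidable whether a system of polynomial equations over $\Z[x,y]$ has a solution in $A$ with non-zero first coordinate.
\end{Cor}
\begin{proof}
Apply Theorem \ref{main} to $\Frac A$, and write all unknowns over a common denominator.
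\end{proof}

\subsection*{Function fields and analytic functions}
Fields which occur in geometry are covered by the theorem after a finite extension.

\begin{Cor}\label{function}
Let $K$ be one of the following fields:
\begin{enumerate}
\item a finitely generated extension of transcendence degree at least $2$ of a field of characteristic $0$,
\item the fraction field of an excellent henselian local domain of dimension at least $2$ and residue characteristic $0$.
\end{enumerate}
Then $\HT(K;c)$ is undecidable for some finite tuple $c$.
\end{Cor}
\begin{proof}
In both cases, $K$ is the fraction field of a regular local ring $R$ of dimension $n\geq2$ which contains a field $k$ of characteristic $0$ and has residue field finite over $k$. In case (1), take the local ring at a smooth closed point of a model. In case (2), the given ring has a coefficient field $k$ by Hensel's Lemma. Take the local ring at a closed point of a resolution of singularities (\cite{Hir64}); by the dimension formula, it has the same dimension as the given ring.

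Let $x_1,\dots,x_n$ be a regular system of parameters of $R$. The completion of $R$ is $k'[[x_1,\dots,x_n]]$ for a finite extension $k'$ of $k$. Theorem \ref{main} applies to the finite extension $Kk'$ of $K$, and we conclude by \S\ref{dioph}.
\end{proof}

\begin{Cor}\label{mero}
Let $n\geq2$, and let $x_1,\dots,x_n$ be the coordinates on $\C^n$. Let $K$ be the field of meromorphic functions on a connected open neighbourhood of $0$, or the field of germs of meromorphic functions at $0$. Then $\HT(K;x_1,x_2)$ is undecidable.
\end{Cor}
\begin{proof}
Taylor expansion at $0$ embeds $K$ into $\C((x_1,\dots,x_n))$.
\end{proof}

For entire functions, the inequation in Corollary \ref{ring} can be removed.

\begin{Cor}\label{entire}
Let $A$ be the ring of entire functions on $\C^n$, where $n\geq2$. Then $\HT(A;x_1,\dots,x_n)$ is undecidable.
\end{Cor}
\begin{proof}
By Picard's theorem, $c(c-1)$ is a unit of $A$ if and only if $c\in\C\setminus\{0,1\}$. Hence $g\in A$ is non-zero if and only if there are $c_i,g_i,e\in A$ such that $e$ and all $c_i(c_i-1)$ are units and
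$$g=e+\sum_{i=1}^n(x_i-c_i)g_i.$$
This condition is given by polynomial equations, so Corollary \ref{ring} applies.
\end{proof}

\subsection{Finite and PAC residue fields}
In positive residue characteristic, the linear terms in Proposition \ref{rigid} only see integers modulo $p$. We now take a different route and define a valuation. The use of norm forms and quadratic forms for this purpose goes back to Julia Robinson; see \cite{BDD23} for function fields in one variable.

Fix a prime $\ell$. Given elements $x,s$ of a field $K$, put
$$r_b=\frac{b^\ell}{b^\ell-s},\qquad g_b=s+(sr_b)^\ell\qquad(b\in K),$$
and
$$S(x,s)=\{a\in K\mid 1-xg_ba^\ell\text{ is a norm from }K(x^{1/\ell})\text{ for some }b\in K\}.$$
We only use these when neither $x$ nor $s$ is an $\ell$th power. Then $S(x,s)$ is existentially definable with parameters $x,s$. Note that $-x$ is the norm of $-x^{1/\ell}$.

\begin{Lem}\label{sound}
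Let $w$ be a discrete valuation on $K$ with uniformizer $x$. Assume that $s\in\cO_w$ and that its residue is a uniformizer for some discrete valuation on $Kw$. Then $w(g_b)=0$ for all $b\in K$, and $S(x,s)\subseteq\cO_w$.
\end{Lem}
\begin{proof}
Let $v$ be the composition of $w$ with the given valuation on $Kw$. Then $v(s)$ is the least positive value, so $v(b^\ell)\neq v(s)$. Hence $v(r_b)\geq0$ and $v(g_b)=v(s)$. Thus $g_b$ is a $w$-unit whose residue is not an $\ell$th power.

The extension $K(x^{1/\ell})/K$ is totally ramified at $w$. Therefore
\begin{equation}\label{norm}
\text{a $w$-unit which is a norm has residue in }(Kw)^{\times\ell}.
\end{equation}
If $w(a)<0$, then $1-xg_ba^\ell\in(-x)a^\ell g_b(1+\m_w)$. As $-x$ and $a^\ell$ are norms, (\ref{norm}) shows that this element is not a norm.
\end{proof}

The assumption on the residue field enters only through the next lemma.

\begin{Lem}\label{points}
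There is a bound $q_0$, depending only on $\ell$, with the following property. Let $F$ be a field of characteristic different from $\ell$ which is PAC, or finite with at least $q_0$ elements. For every $\alpha\in F^\times$ there is $\beta\in F$ with $\beta^\ell\neq\alpha$ and
$$\alpha+\Bigl(\frac{\alpha\beta^\ell}{\beta^\ell-\alpha}\Bigr)^{\ell}\in F^{\times\ell}.$$
\end{Lem}
\begin{proof}
Consider the plane curve $Z^\ell=\alpha(T^\ell-\alpha)^\ell+\alpha^\ell T^{\ell^2}$. Over the algebraic closure, the right-hand side equals
$$\alpha\prod_\gamma\bigl((1-\gamma)T^\ell-\alpha\bigr),$$
where $\gamma$ runs through the $\ell$ solutions of $\gamma^\ell=-\alpha^{\ell-1}$. This polynomial is non-constant and has only simple roots, so the curve is absolutely irreducible. We need an $F$-point with $Z\neq0$ and $T^\ell\neq\alpha$, which excludes at most $2\ell^2$ points. If $F$ is PAC, the curve has infinitely many $F$-points. If $F$ is finite, use the Weil bound (\cite{FJ08}, Theorem 5.4.1).
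\end{proof}

From now on, $R$ is a regular henselian local ring of dimension $2$, with maximal ideal $(x,y)$, residue field $k$ and fraction field $K$. The \emph{order valuation} $w$ is given on $R$ by $w(a)=\max\{i\mid a\in(x,y)^i\}$. We put $s=y/x$, so that $Kw=k(s)$.

Blow up the closed point of $\Spec R$. The exceptional curve is the projective line over $k$ with coordinate $s$, and $\cO_w$ is the local ring at its generic point. For a closed point $d$ of this curve, let $\cO_d$ be the local ring of the blow-up at $d$, with maximal ideal $\m_d$ and residue field $k(d)$. We have $x,y\in\m_d$, and each element of $\cO_w$ lies in $\cO_d$ for all but finitely many $d$.

Let $\pi$ be a prime element of $R$, and let $\kappa(\pi)=\Frac(R/\pi)$. The strict transform of $\Spec(R/\pi)$ is integral and finite over $R/\pi$. As $R$ is henselian, it is the spectrum of a henselian local ring. So it meets the exceptional curve in a single point $d$, which we call the \emph{direction} of $\pi$. This point is the only zero of the leading form of $\pi$. Furthermore $\cO_d\subseteq R_{(\pi)}$, and the image of $\cO_d$ in $\kappa(\pi)$ is henselian with residue field $k(d)$.

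\begin{Prop}\label{complete}
Assume that $\ell$ is invertible in $R$, that $R$ contains a primitive $\ell$th root of unity, and that $k$ is PAC or finite with at least $q_0$ elements. Then $\cO_0\subseteq S(x,s)$, where $0$ denotes the point $s=0$.
\end{Prop}
\begin{proof}
Take $a\in\cO_0$; we may assume $a\neq0$. Let $D$ be the finite set of points $d\neq0,\infty$ with $a\notin\cO_d$. For $d\in D$, let $\alpha_d\in k(d)^\times$ be the residue of $s$. Lemma \ref{points} applies to $k(d)$, since finite extensions of PAC fields are PAC, and gives an element $\beta_d\in k(d)$. By the Chinese Remainder Theorem, there is a monic polynomial $p\in R[T]$ of positive degree whose reduction satisfies $\overline{p}(0)=1$ and $\overline{p}(\alpha_d)=\beta_d$ for all $d\in D$. Put
$$b=p(s),\qquad r=r_b,\qquad g=g_b,\qquad h=1-xga^\ell.$$
By Lemma \ref{sound}, $h\in1+\m_w$. We show that $h$ is a norm. Call $g$ a \emph{power at} $d$ if $g\in K^{\times\ell}e$ for some $e\in\cO_d^\times$ with residue in $k(d)^{\times\ell}$.

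\emph{Claim 1:} For every $d$, either $ga^\ell\in\cO_d$ or $g$ is a power at $d$.

\emph{Proof of Claim 1:} If $d=0$, then $b^\ell-s$ is a unit of $\cO_d$, so both $g$ and $a$ lie in $\cO_d$. For the next two cases, write
$$g=(sr)^\ell\bigl(1+s^{1-\ell}r^{-\ell}\bigr).$$
If $d=\infty$, then $s^{-1}\in\m_d$ and $r^{-1}=1-sb^{-\ell}\in1+\m_d$. If $d\neq0,\infty$ and $b^\ell-s\in\m_d$, then $s$ and $b$ are units and $r^{-1}\in\m_d$. In both cases the second factor lies in $1+\m_d$, so $g$ is a power at $d$. At all remaining points we have $g\in\cO_d$. There, either $a\in\cO_d$, or $d\in D$ and $g$ is a power at $d$ by the choice of $\beta_d$.

\emph{Claim 2:} Let $\pi\nmid x$ be a prime element with $\ell\nmid\ord_\pi h$. Then $x$ is an $\ell$th power in $\kappa(\pi)$.

\emph{Proof of Claim 2:} Let $d$ be the direction of $\pi$. If $ga^\ell\in\cO_d$, then $h\in1+\m_d$ and $\ord_\pi h=0$. So by Claim 1 we have $h=1-xc^\ell e$, where $c\in K^\times$ and $e\in\cO_d^\times$ has residue in $k(d)^{\times\ell}$. If $\ord_\pi c\neq0$, then $\ell$ divides $\ord_\pi h$. Hence $\ord_\pi c=0$ and $\ord_\pi h>0$, that is, $xc^\ell e=1$ in $\kappa(\pi)$. By Hensel's Lemma, $e$ is an $\ell$th power in $\kappa(\pi)$. This proves Claim 2.

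The ring $R[x^{1/\ell}]$ is regular and local, and hence factorial. A prime $\pi$ as in Claim 2 splits completely in it, so $\pi$ is a unit times the norm of a prime element. Since $-x$ and all $\ell$th powers are norms, it follows that $h=e_0h_0$, where $e_0\in R^\times$ and $h_0$ is a norm. By (\ref{norm}) and $h\in1+\m_w$, the residue of $e_0$ is an $\ell$th power in $k(s)$, and therefore in $k$. By Hensel's Lemma, $e_0$ is an $\ell$th power in $R$. Thus $h$ is a norm.
\end{proof}

\begin{Thm}\label{def}
Let $R$ be a regular henselian local ring of dimension $2$ with maximal ideal $(x,y)$, whose residue field is finite or PAC. Then the valuation ring of the order valuation is existentially definable in $\Frac R$ with parameters $x,y$.
\end{Thm}
\begin{proof}
Choose a prime $\ell$ and a multiple $N\geq q_0$ of $\ell$ which are invertible in $R$, and let $\zeta$ be a primitive $N$th root of unity. The integral closure of $R$ in $K(\zeta)$ is again a regular henselian local ring with maximal ideal $(x,y)$. Its residue field is $k(\zeta)$, and its order valuation extends $w$. By \S\ref{dioph}, we may therefore assume that the hypotheses of Proposition \ref{complete} hold.

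Lemma \ref{sound} and Proposition \ref{complete}, applied also with $x$ and $y$ interchanged, give
$$\cO_0\subseteq S(x,y/x)\subseteq\cO_w\qquad\text{and}\qquad\cO_\infty\subseteq S(y,x/y)\subseteq\cO_w.$$
Take $a\in\cO_w$ and write $a=c/(c_0c_1)$ with $c,c_0,c_1\in R$, where $c_1$ collects the prime factors of the denominator which have direction $0$. Then $c_0/x^{w(c_0)}$ is a unit of $\cO_0$, and $c_1/y^{w(c_1)}$ is a unit of $\cO_\infty$. Since $w(c)\geq w(c_0)+w(c_1)$, we get
$$a=\frac{c}{c_0\,x^{w(c_1)}}\cdot\frac{x^{w(c_1)}}{c_1}$$
with the first factor in $\cO_0$ and the second in $\cO_\infty$. Hence
$$\cO_w=\{a_0a_1\mid a_0\in S(x,y/x),\ a_1\in S(y,x/y)\}.\qedhere$$
\end{proof}

To deduce undecidability, we use that $\HT(k(s);s)$ is undecidable when $k$ has positive characteristic. For finite $k$ this is due to Pheidas (\cite{Phe91}) and Videla (\cite{Vid94}). For arbitrary $k$ it is proved in the recent preprint \cite{Ex26}, which we need only when $k$ is infinite.

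\begin{Cor}\label{charp}
Let $k$ be a finite or PAC field of characteristic $p>0$. Then $\HT(K;x,y)$ is undecidable if
\begin{enumerate}
\item $K$ is the fraction field of a regular henselian local ring of dimension $2$ with maximal ideal $(x,y)$ and residue field $k$, or
\item $K=k((x,y,x_3,\dots,x_n))$ for some $n\geq2$.
\end{enumerate}
\end{Cor}
\begin{proof}
(1) Lift a system of equations over $\F_p[s]$ to polynomials $f_j$ over $\Z[s]$. The system is solvable in $k(s)=Kw$ if and only if there is a tuple $a$ from $\cO_w$ with $f_j(a)/x\in\cO_w$ for all $j$. By Theorem \ref{def}, this is an existential sentence about $K$.

(2) Use the sentence which (1) provides for $k((x,y))$. If the system is solvable in $k(s)$, the sentence holds in $k((x,y))$ and hence in $K$. Conversely, Lemma \ref{sound} applies to the order valuation of $K(\zeta)$. So in $K$, the formula from Theorem \ref{def} defines a subset of the ring of the order valuation. If the sentence holds in $K$, the system is therefore solvable in the residue field $k(s,x_3/x,\dots,x_n/x)$. As $k(s)$ is infinite, such a solution specializes to a solution in $k(s)$.
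\end{proof}

\begin{Ex}
Hilbert's tenth problem is undecidable over $\F_q((x,y))$ with coefficients in $\F_p[x,y]$. Taking $(x,y)=(p,T)$, it is also undecidable over the fraction field of $\Z_p[[T]]$ with coefficients in $\Z[T]$.
\end{Ex}

\end{document}
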